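# Stability conditions on the Kuznetsov components of all Fano complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Bridgeland stability conditions on the graded singularity category of every positively graded complex complete intersection. In particular, the Kuznetsov component of every smooth Fano complete intersection has a numerical stability condition with proper moduli spaces. We also prove Toda's Gepner conjecture for arbitrary weights.

## 1. Introduction

Let $X\subset\mathbb P^{\nu-1}$ be a smooth complex Fano complete intersection of multidegree $(d_1,\dots,d_k)$ and index $i_X=\nu-\sum d_j$. Its Kuznetsov component is
$$\mathrm{Ku}(X)=\langle\mathcal O_X,\dots,\mathcal O_X(i_X-1)\rangle^\perp\subset D^b(X).$$
We settle the question of whether $\mathrm{Ku}(X)$ always carries a stability condition.

**Previous results.** Bayer, Lahoz, Macrì and Stellari [BLMS] treated cubic fourfolds and a list of Fano threefolds. Wu [Wu] treated hypersurfaces of degrees $3,4,6$ and intersections of three quadrics. Aravena, Liu and Tevelev [ALT] treated all smooth hypersurfaces in projective space, proving Toda's conjecture [Tod] for the standard grading.

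To my knowledge, the only cases of codimension at least two known in all dimensions were intersections of two or three quadrics. Li's theorem [Li] that $D^b(X)$ has stability conditions does not pass to admissible subcategories. The hypersurface arguments use a symmetry that rotates all phases equally. For unequal degrees, Kuznetsov and Perry [KP] showed that no Serre-invariant stability condition exists, so this symmetry is unavailable.

**New results.**

**Theorem A.** *For every smooth Fano complete intersection $X$, the category $\mathrm{Ku}(X)$ has a numerical stability condition. It satisfies a mass–Hom bound and the support property for the full numerical Grothendieck group. Its semistable objects of fixed class and phase have proper good moduli spaces.*

This follows from a statement with arbitrary weights and no smoothness assumption.

**Theorem B.** *Let $A=\mathbb C[x_1,\dots,x_\nu]/(f_1,\dots,f_k)$, where $\deg x_i=a_i>0$, $k\ge1$, and the $f_j$ form a homogeneous regular sequence of degrees $d_j$. For every $\varepsilon>0$, the category $D^{\rm gr}_{\rm sg}(A)$ has a stability condition $(Z,P)$ such that:*

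1. *$Z$ is a linear combination of the functionals $\chi(\mathbb C(a),-)$, and $\sum_n\dim\operatorname{Hom}(\mathbb C(a),E[n])\le C_a|Z(E)|$ for all semistable $E$.*
2. *$P(\phi)(1)\subset P\big[\phi+\tfrac2{d_{\max}}-\varepsilon,\ \phi+\tfrac2{d_{\min}}+\varepsilon\big]$ for all $\phi$.*

*If $k=1$, one can take $\varepsilon=0$ and $Z(E(1))=e^{2\pi i/d_1}Z(E)$.*

**Corollary C.**

1. *Toda's conjecture holds for every weighted homogeneous polynomial $f$ of degree $d$ with an isolated singularity. That is, $\mathrm{HMF}^{\rm gr}(f)$ has a stability condition with $P(\phi)(1)=P(\phi+2/d)$ whose central charge is the supertrace of $e^{2\pi i/d}$.*
2. *For $X$ as in Theorem A with all $d_j\ge2$, the infimum of the global dimensions of stability conditions on $\mathrm{Ku}(X)$ equals the upper Serre dimension $\dim X-2i_X/d_{\max}$.*

We do not treat the smaller "refined" residual categories of [KP].

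**Method.** Kawatani [Kaw, §§4–5], using [CP], glues two copies of a stability condition on the category of morphisms with their phases aligned. Semistability is then tested componentwise. When the central charge is real, he goes on to rotate one copy against the other.

We extend aligned gluing in §2. In §3 we carry out the rotation for arbitrary central charges and control it by a maximum principle. In §5 we use this on the open stratum of the hybrid Landau–Ginzburg model of $A$. That step also uses Polishchuk's induction [Pol], Li's descent from $(\mathbb P^1)^m$ to $\mathbb P^m$, and the embeddings into Fermat polynomials from [Wu, ALT]. In §6 we handle the closed stratum by aligned gluing again and join the strata, making the closed one very light. This is related in spirit to [Ach, BPPW].

## 2. Conventions and two lemmas

Small categories are $\mathbb C$-linear, idempotent complete, dg enhanced and triangulated, with finite-dimensional Hom spaces. Stability conditions satisfy the support property for some lattice of finite rank. We write $E_{>\phi}$, $E_{\le\phi}$ for Harder–Narasimhan (HN) truncations.

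The mass $\mu(E)$ is the sum of $|Z|$ over the HN factors. It is subadditive in triangles [Ike, Prop. 3.3]. A *mass–Hom bound* means that $\sum_n\dim\operatorname{Hom}(G,E[n])\le C_G\,\mu(E)$ for all $G,E$.

For an autoequivalence $\Theta$, write $\Theta\ge c$ if $\Theta P(\phi)\subset P(\ge\phi+c)$ for all $\phi$. Define $\Theta\le c$ similarly; it is equivalent to $\Theta^{-1}\ge-c$. These bounds add under composition. We identify a line bundle with the functor of tensoring by it.

We use the following standard facts [Bri, Bay].

- Stability of an object is open, and semistability is closed.
- If $E\in P(\phi)$, then its HN filtration for any sufficiently close stability condition is a filtration in $P(\phi)$.
- Within a connected component, masses are uniformly comparable, with constants tending to $1$ as two stability conditions approach each other.
- **Deformation theorem** [Bay, Thm. 1.2]. Let $Q$ be a quadratic form that is nonnegative on semistable classes and negative definite on $\ker Z$. Paths and homotopies of central charges starting at $Z$, whose kernels are $Q$-negative definite, lift uniquely to stability conditions. The form $Q$ stays nonnegative on semistable classes.

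**Lemma 2.1 (aligned gluing).** *Let $(Z,P)$ be a stability condition on $\mathcal C$. Let $i:\mathcal C\to\mathcal T$ be exact, with image generating $\mathcal T$ as a thick subcategory, and suppose $Z=Z_{\mathcal T}\circ i$. Assume that*
$$\operatorname{Hom}(X,X'[1])\to\operatorname{Hom}(iX,iX'[1])$$
*is surjective for all semistable $X,X'$ with $\phi(X)>\phi(X')$. Then the extension closures of the $iP(\phi)$ form a slicing of $\mathcal T$ compatible with $Z_{\mathcal T}$.*

*Proof.* The hypothesis applied to $X'[-1]$ gives the required Hom vanishing.

Let $E$ be an iterated extension of $iX_1,\dots,iX_n$, subobjects first, with all $X_a$ stable. By the support property, the possible values of $\sum\mu(X_a)$ form a discrete set. Choose a presentation minimizing this sum, and then minimizing the number of pairs $a<b$ with $\phi(X_a)<\phi(X_b)$.

Suppose $\phi(X_a)<\phi(X_{a+1})$. The corresponding two-step extension is $iX$ for a triangle $X_a\to X\to X_{a+1}$. This triangle does not split, since otherwise we could swap the factors. So the phase difference is at most $1$. If it is $1$, the connecting map is an isomorphism and $X=0$, contradicting minimality.

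Otherwise the charges of the HN factors of $X$ are nonnegative combinations of $Z(X_a)$ and $Z(X_{a+1})$. Minimality gives $\mu(X)\ge\mu(X_a)+\mu(X_{a+1})$, which forces exactly two factors, of charges $Z(X_{a+1})$ and $Z(X_a)$. The first maps isomorphically onto $X_{a+1}$. This splits the triangle, a contradiction.

So the triangulated subcategory generated by $i\mathcal C$ has HN filtrations. It has a bounded t-structure, hence is idempotent complete [LC], hence equals $\mathcal T$. ∎

The next lemma is a variant of [Bri, §7].

**Lemma 2.2.** *Let $P$ be a slicing, let $Z$ factor through a class map $v$ of finite rank, and let $0<\eta<1/20$. Suppose every nonzero $E\in P(\phi)$ satisfies $Z(E)\in\mathbb R_{>0}e^{i\pi[\phi-\eta,\phi+\eta]}$ and $\|v(E)\|\le C|Z(E)|$. Then there is a stability condition $(Z,P')$ with $P'(\phi)\subset P[\phi-\eta,\phi+\eta]$.*

*Proof.* Put $Z_\theta=e^{-i\pi\theta}Z$. There is $c>0$ such that
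$$\operatorname{Re}Z_\theta(E)\ge c\max(1,\|v(E)\|)\quad\text{for }0\ne E\in P[\theta-4\eta,\theta+4\eta].\tag{2.1}$$
In the heart $\mathcal B_\theta=P(\theta-\frac12,\theta+\frac12]$, let $\mathsf T_\theta$ consist of the objects all of whose nonzero quotients have $\operatorname{Im}Z_\theta>0$. Let $\mathsf F_\theta$ consist of those all of whose subobjects have $\operatorname{Im}Z_\theta\le0$. These classes are orthogonal and extension closed. They contain the objects of $\mathcal B_\theta$ of phases $>\theta+\eta$ and $<\theta-\eta$, respectively.

For $E\in P[\theta-\eta,\theta+\eta]$, consider the subobjects $N$ such that $N$ and $E/N$ have phases in the same interval. By (2.1) they have finitely many classes. Choose $N$ maximizing $\operatorname{Im}Z_\theta$, and then minimizing $\operatorname{Re}Z_\theta$. Then $N\in\mathsf T_\theta$ and $E/N\in\mathsf F_\theta$. Indeed, a violation gives a better choice after moving HN parts of phase $>\theta+\eta$ into the subobject and those of phase $<\theta-\eta$ into the quotient.

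Thus $(\mathsf T_\theta,\mathsf F_\theta)$ is a torsion pair. Tilting gives a t-structure with aisle $U_\theta\subset P(\ge\theta-\eta)$ and right orthogonal $V_\theta\subset P(\le\theta+\eta)$.

We claim that $\operatorname{Hom}(U_{\theta'},V_\theta)=0$ for $\theta'>\theta$. After truncation, a nonzero map gives a nonzero map $E\to F$ in $P[\theta'-\eta,\theta+\eta]$, with $E\in\mathsf T_{\theta'}$ and $F\in\mathsf F_\theta$. Its image $I$ in $\mathcal B_\theta$ has phases in the same interval, and $\operatorname{Im}Z_\theta(I)\le0$. The cokernel of $E\to I$ in $\mathcal B_{\theta'}$ has phases $>\theta+\frac12$, so $\operatorname{Im}Z_{\theta'}(I)>0$. These two inequalities are incompatible.

So the aisles are nested. By (2.1), the $U_\theta$-truncation of a given object jumps at only finitely many $\theta$. The jumps lie in
$$P'(\theta)=\bigcap_{\theta'<\theta}U_{\theta'}\cap\bigcap_{\theta'>\theta}V_{\theta'},$$
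on whose nonzero objects $Z_\theta$ is real and positive. This gives HN filtrations, and (2.1) gives the support property. ∎

## 3. Products and a comparison principle

Let $\mathcal D$ be the bounded derived category of a finite acyclic quiver. Call a stability condition $\tau$ on $\mathcal D$ *sparse* if the closure of its set of phases has measure zero. For $\lambda$ in the open unit disc $\Delta$, put
$$Z_\lambda=Z_\tau+\lambda\overline{Z_\tau},\qquad F_\lambda(\psi)=\psi+\tfrac1\pi\operatorname{Arg}(1+\lambda e^{-2\pi i\psi}).$$
The increasing function $F_\lambda$ is the change of phase under $z\mapsto z+\lambda\bar z$. A *holomorphic family* is a continuous family of stability conditions with holomorphically varying central charge.

**Theorem 3.1.** *Let $\sigma$ be a stability condition on $\mathcal C$, and let $\tau$ be sparse. There is a holomorphic family $\rho_\lambda=(Z_\sigma\otimes Z_\lambda,P_\lambda)$ on $\mathcal C\otimes\mathcal D$, for $\lambda\in\Delta$, with the following properties.*

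*(a) $X\boxtimes Y\in P_\lambda(\phi+F_\lambda(\psi))$ for $X\in P_\sigma(\phi)$ and $Y\in P_\tau(\psi)$.*

*(b) Let $\rho'_\lambda$ be a holomorphic family on $\mathcal T'$, and let $\Phi:\mathcal C\otimes\mathcal D\to\mathcal T'$ be exact. If $\Phi(X\boxtimes Y)\in P'_\lambda(\ge\phi+F_\lambda(\psi))$ for all such $X,Y$ and all $\lambda$, then $\Phi P_\lambda(\phi)\subset P'_\lambda(\ge\phi)$ for all $\phi,\lambda$.*

*(c) If $\sigma$ has a mass–Hom bound, so does $\rho_\lambda$.*

The existence statement overlaps with [ALT, §3]. We will also need the comparison property (b).

*Proof.* **Boundary points.** Call $\theta$ *good* if $\theta+\frac12$ is outside the closure of the phases of $\tau$. Then $\mathcal A_\theta=P_\tau(\theta-\frac12,\theta+\frac12]$ has finite length. Its simple objects $S_a$ are stable and form a basis of $K_0(\mathcal D)$. For $\lambda_\theta=e^{2\pi i\theta}$, all $Z_{\lambda_\theta}(S_a)$ lie in $\mathbb R_{>0}e^{i\pi\theta}$.

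If $\phi(X)>\phi(X')$, the Künneth formula gives
$$\operatorname{Hom}(X\boxtimes S_a,X'\boxtimes S_b[1])=\operatorname{Hom}(X,X'[1])\otimes\operatorname{Hom}(S_a,S_b).$$
Apply Lemma 2.1 to $(X_a)\mapsto\bigoplus X_a\boxtimes S_a$. We get a slicing $R_\theta$, where $R_\theta(\phi)$ is the extension closure of the $P_\sigma(\phi)\boxtimes S_a$. Adding $\theta$ to its phases gives a stability condition with charge $Z_\sigma\otimes Z_{\lambda_\theta}$. It inherits the support property and any mass–Hom bound from $\sigma$. For the quiver $\bullet\to\bullet$, this is Kawatani's construction.

**Deformation.** Fix a good $\theta$ and a support form $Q_0$ for this stability condition. Put $U=Z_\sigma\otimes Z_\tau$ and $V=Z_\sigma\otimes\overline{Z_\tau}$. Its semistable objects satisfy $|U|=|V|$. On $\ker(U+\lambda V)$ we have
$$|U|^2-|V|^2=-(1-|\lambda|^2)|V|^2 .$$
Let $\Omega$ be the convex hull of $\lambda_\theta$ and a closed disc in $\Delta$. Suppose $\lambda\in\Omega$, and a unit vector in this kernel has $Q_0\ge0$. It is not in $\ker(U+\lambda_\theta V)$, so $\lambda\neq\lambda_\theta$ and $V\ne0$. Hence the displayed quantity is negative.

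By compactness, $Q_0+c(|U|^2-|V|^2)$ is negative definite on all these kernels for $c\gg0$. The deformation theorem produces $\rho_\lambda$ on every $\Omega$, hence on $\Delta$. Comparability of masses gives (c). Letting $c\to\infty$ gives an analogue of Liu's inequality [Liu]:
$$|V|\le|U|\quad\text{on all }\rho_\lambda\text{-semistable objects.}\tag{3.1}$$

**Proof of (a).** We may assume that $X,Y$ are stable and $Y\in\mathcal A_\theta$. By Künneth, $X\boxtimes-:\mathcal A_\theta\to R_\theta(\phi)$ is exact and fully faithful, and sends simple objects to simple objects. By induction on length, every subobject of $E=X\boxtimes Y$ is $X\boxtimes Y'$ with $Y'\subset Y$. So $E$ is semistable, of the stated phase, for $\lambda\in\Omega$ near $\lambda_\theta$.

The set of $\lambda\in\Delta$ where $E$ is semistable is closed. At such a point, $\xi=V/(U+\lambda V)$ evaluated on $E$ is a convex combination of its values on the stable factors. By (3.1), these values lie in the round disc $|\xi|\le|1-\lambda\xi|$, and $\xi(E)$ lies on its boundary. So they all coincide, and the factors keep equal phases as $\lambda$ varies. The set is therefore also open, and equals $\Delta$.

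**Proof of (b).** Consider triples $(\lambda,E,E')$ with $E$ and $E'$ semistable for $\rho_\lambda$ and $\rho'_\lambda$, and with $\operatorname{Hom}(\Phi E,E')\ne0$. We must show that $g=\phi(E)-\phi(E')$ is at most $0$.

For any good $\theta$, let $[\alpha,\beta]$ be the smallest interval containing the numbers $F_\lambda(\phi_\tau(S_a))$. By (a), $R_\theta(\phi)\subset P_\lambda[\phi+\alpha,\phi+\beta]$. Hence $P_\lambda(\phi)\subset R_\theta(\ge\phi-\beta)$, and the hypothesis gives $g\le\beta-\alpha$. This bound is at most $1$ and tends to $0$ as $\lambda\to\lambda_\theta$.

The remaining points of $\partial\Delta$ form a closed null set. Let $u:\overline\Delta\to[0,1]$ be continuous, harmonic on $\Delta$, and equal to $1$ on that set. Such a function can be made arbitrarily small at a given interior point. So it suffices to prove $g\le u(\lambda)$.

Suppose $g-u\ge3\eta>0$ for some triple. Choose $r<1$ so that this triple has $|\lambda|<r$, and so that $g-u\le\eta$ for all triples with $|\lambda|=r$. On triples with $|\lambda|\le r$, set
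$$\Xi=g-u(\lambda)+\epsilon\big(|\lambda|^2-\log\mu(E)-\log\mu(E')\big).$$
Masses are uniformly bounded below. So for small $\epsilon>0$ we have $\sup\Xi>2\eta$, while $\Xi<2\eta$ on $|\lambda|=r$.

Take a maximizing sequence with $\lambda_n\to\lambda_*$. Replace its objects by stable factors at $\lambda_*$ that still have a nonzero Hom. Phases change by $o(1)$, and masses grow by at most a factor $1+o(1)$. We obtain a maximizing sequence of stable triples at $\lambda_*$. Their masses and their values of $g$ are bounded, so $\Xi$ takes finitely many values on them.

The supremum is thus attained by a stable triple with $|\lambda_*|<r$. Its objects remain stable nearby, where their phases and log masses are harmonic. So $\Xi$ is strictly subharmonic at a local maximum, a contradiction. ∎

**Corollary 3.2.** *Let $\tau_i$ be sparse on $\mathcal D_i$ for $1\le i\le n$. Then $\bigotimes\mathcal D_i$ has a stability condition with charge $\bigotimes Z_{\tau_i}$, a mass–Hom bound, and the following property. Suppose an autoequivalence $\Theta$ satisfies $\Theta(\boxtimes_iY_i)\cong\boxtimes_i\Theta_i(Y_{\pi(i)})$, where $\pi$ is a permutation and $\Theta_iP_{\tau_{\pi(i)}}(\psi)\subset P_{\tau_i}(\ge\psi+c_i)$ for all $\psi$. Then $\Theta\ge\sum c_i$.*

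*Proof.* Iterating Theorem 3.1 gives a family over $\Delta^n$. By (b) for the identity functor, $\sigma\mapsto\rho_\lambda$ does not increase the distance between slicings. So the family is holomorphic in each variable separately.

Applying (b) one factor at a time extends it to $n$ factors, for any separately holomorphic target family. Take as target the same family at $\lambda_i'=e^{2\pi\sqrt{-1}c_i}\lambda_{\pi(i)}$, with phases lowered by $\sum c_i$. The hypothesis holds by (a) and the identity $F_{e^{2\pi\sqrt{-1}c}\lambda}(\psi+c)=F_\lambda(\psi)+c$. Now evaluate at the origin. ∎

## 4. Factorization categories

Our models are stacks $\mathcal Y=[V/\Gamma]$, with $V$ smooth and quasi-affine and $\Gamma$ diagonalizable. The potential $W$ is a section of the line bundle of a character $\chi_0$ of infinite order. Write $\mathrm{QF}(\mathcal Y)$ for the coderived category of quasi-coherent factorizations, and $\mathrm{MF}(\mathcal Y)$ for its compact objects. We use the following standard facts [BFK, Hir, FK].

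- $\mathrm{QF}$ is compactly generated by factorizations on vector bundles, and $\chi_0\cong[2]$.
- Complexes of sheaves act by tensor product. Base change, the projection formula and duality hold.
- $\mathrm{MF}$ of an open substack is the idempotent completion of the quotient by the kernel of restriction. It vanishes off the critical locus.
- For a regular embedding $i$ with normal bundle $\mathcal N$, the fibre of $i^*i_*E\to E$ is filtered by the objects $E\otimes\wedge^r\mathcal N^\vee[r]$, $r\ge1$.
- If $[V/\ker\chi_0]$ has finite diagonal, then $\mathrm{MF}(\mathcal Y)$ is a smooth dg category [FK, §2].

For $A$ as in Theorem B, put $\deg x_i=(a_i,0)$, $\deg p_j=(-d_j,1)$ and $\chi_0=(0,1)$. The *hybrid model* is
$$Y=[(\mathbb A^\nu_x\times(\mathbb A^k_p\setminus0))/\mathbb G_m^2],\qquad W=\sum p_jf_j(x).$$
There is an equivalence $D^{\rm gr}_{\rm sg}(A)\simeq\mathrm{MF}(Y)$ [BW, Hir]. It takes $(1)$ to $t=\mathcal O(1,0)$, and $\mathbb C$ to the structure sheaf of $Y^0=\{x=0\}$.

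Each model below is a vector bundle with a specified zero section $\iota:\mathcal Y^0\to\mathcal Y$, on which $W$ vanishes. In each case $\mathrm{MF}(\mathcal Y^0)$ has a full exceptional collection of line bundles. Let $\mathcal G$ be their sum, and put
$$h(E)=\sum_n\dim\operatorname{Hom}(\iota_*\mathcal G,E[n]).$$
Let $\mathrm{QF}_0(\mathcal Y)$ be the category of objects supported on $\mathcal Y^0$. It is compactly generated by $\iota_*\mathcal G$. Let $\mathrm{Fin}(\mathcal Y)\subset\mathrm{QF}_0(\mathcal Y)$ consist of the objects with $h<\infty$.

Call a stability condition *controlled* if $Z$ is a linear combination of functionals $\chi(\iota_*F,-)$ with $F$ coherent, and $h\le C|Z|$ on semistable objects. These conditions imply the support property for the lattice defined by these functionals. On $\mathrm{MF}(Y)$ they amount to condition (1) of Theorem B.

Given a slicing $P$ of $\mathrm{Fin}(\mathcal Y)$, let $U_\phi\subset\mathrm{QF}_0(\mathcal Y)$ be the closure of $P(>\phi)$ under colimits and extensions. It is the aisle of a t-structure [Lur, 1.4.4.11], whose truncations extend the HN truncations. Call a cocontinuous endofunctor *nonnegative* if it preserves every $U_\phi$. This property is stable under composition, extensions, colimits and summands.

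**Lemma 4.1 (after [Pol]).** *Let $\Psi:\mathrm{QF}_0(\mathcal Y')\to\mathrm{QF}_0(\mathcal Y)$ have a conservative right adjoint $\Phi$. Assume that $\Psi$ takes each $\iota_*F'$, with $F'$ coherent, to a finite extension of shifts of objects of the same form. Let $(Z',P')$ be controlled on $\mathrm{Fin}(\mathcal Y')$, with $\Phi\Psi$ nonnegative. Then $(Z'\circ\Phi,\Phi^{-1}P')$ is a controlled stability condition on $\mathrm{Fin}(\mathcal Y)$.*

*Proof.* The functor $\Psi$ takes a compact generator to a compact generator. So $\Phi$ is cocontinuous, and $h(E)$ and $h(\Phi E)$ bound each other up to constants.

Let $U_\phi$ be the aisle generated by $\Psi P'(>\phi)$. Nonnegativity gives $\Phi U_\phi\subset U'_\phi$, and adjunction gives $\Phi(U_\phi^\perp)\subset U_\phi'^\perp$. Hence $\Phi$ commutes with truncations, and the truncations preserve $\mathrm{Fin}(\mathcal Y)$.

By conservativity, $\Phi E\in P'(>\phi)$ implies $E\in U_\phi$, and $\Phi E\in P'(\le\phi)$ implies $E\in U_\phi^\perp$. This gives Hom vanishing and lifts HN filtrations. Control follows by adjunction. ∎

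**Lemma 4.2.** *Let $\mathcal T$ be smooth, with a generator $G$ such that $\operatorname{Hom}(G,G[n])=0$ for $n\ll0$. For each $N$ there are $N',C$ with the following property. Suppose $E,M\in\operatorname{Ind}\mathcal T$ satisfy:*

- *$H^n=\operatorname{Hom}(G,M[n])$ is finite-dimensional, and zero for $n<-N$;*
- *$\operatorname{Hom}(E,\bigoplus_{n>N}V_n\otimes G[-n])=0$ for all vector spaces $V_n$.*

*Then every map $E\to M$ factors through an iterated extension of at most $C\sum_{|n|\le N'}\dim H^n$ objects $G[n]$ with $|n|\le N'$.*

*Proof.* By smoothness, $M$ is a retract of an iterated extension $X$ of objects $\bigoplus_nH^n\otimes G[a-n]$. Here $a$ runs through a finite list independent of $M$. We factor maps $E\to X$ by induction on the length of this list.

Write $X'\to X\to X''$, with $X''$ the last layer. The map $E\to X''$ factors through the finite subsum $Q$ over $n\le N+a$. The fibre $E_1$ of $E\to Q$ maps to $X'$. It satisfies the second hypothesis with a larger constant, depending only on $N$ and $a$.

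By induction, $E_1\to X'$ factors through an object $E_1'$ of the required kind. Then $E\to X$ factors through the homotopy pushout $E\sqcup_{E_1}E_1'$, which is an extension of $Q$ by $E_1'$. ∎

## 5. The open stratum

Multiplying all weights by $3$ replaces $D^{\rm gr}_{\rm sg}(A)$ by three orthogonal copies, with $(3)$ acting as the old $(1)$. So we may assume that all $d_j\ge3$.

Put $d=d_{\max}$. Rename the equations of degree $d$ as $g_0,\dots,g_m$, with variables $p_0,\dots,p_m$. Write $f_l$ for the other equations and $p'_l$ for their variables, and put $e_l=d-d_l>0$. Let $L=\mathcal O(-d,1)$, so that $t^dL\cong[2]$.

Let $S\subset Y$ be the open substack where some $p_j\neq0$. It is the total space of $\bigoplus t^{a_i}\oplus\bigoplus t^{e_l}L$ over $S^0=\mathbb P^m\times B\mathbb G_m$, with $L=\mathcal O_{\mathbb P^m}(1)$. Let $K_r$ be the Koszul complex on the $r$-th powers of the fibre coordinates $x_i,p'_l$.

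**Lemma 5.1.** *Local cohomology along $S^0$ is an equivalence $\mathrm{MF}(S)\to\mathrm{Fin}(S)$.*

*Proof.* Call $M$ *complete* if $M\cong\operatorname{holim}M\otimes K_r$. Local cohomology identifies the complete objects with $\mathrm{QF}_0(S)$ [DG], and it preserves $h$. So it suffices to show that compact objects are complete, and that complete objects with $h<\infty$ are compact.

Coherent sheaves on $S$ have $\mathbb G_m$-weights bounded below. Compute Homs using a finite affine cover of $\mathbb P^m$. For compact $E,F$ we find a constant $c$ such that
$$\operatorname{Hom}(E,F\otimes t^{-w}L^b[n])=0\quad\text{for all }b\text{ and all }w>dn/2+c.\tag{5.1}$$
The fibre of $\mathcal O\to K_r$ is built from boundedly shifted line bundles $t^{-w}L^b$ with $w\ge r$. So compact objects are complete. For a generator $G$, the same argument shows that any $Q=\bigoplus_{n>N}V_n\otimes G[-n]$ is complete.

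Now let $M$ be complete with $h(M)<\infty$. Then $\iota^!M$ is compact, hence so are $M\otimes K_1$ and $M\otimes K_1^\vee$. The complex $K_r$ is filtered by twists $K_1\otimes t^{-w}L^b$ with $w\ge0$. The fibre of $K_{r+1}\to K_r$ is filtered by such twists with $w\ge r$.

By (5.1), each tower $\operatorname{Hom}(G,M\otimes K_r[n])$ stabilizes. Therefore $\operatorname{Hom}(G,M[n])$ is finite-dimensional, and zero for $n\ll0$.

Next apply (5.1) to $M\otimes K_1^\vee$ and $G$. For large $N$ it gives $\operatorname{Hom}(M,Q\otimes K_r[n])=0$ for all $r$ and all $n\le0$. Hence $\operatorname{Hom}(M,Q)=0$. Lemma 4.2, applied to $\mathrm{id}_M$, shows that $M$ is compact. ∎

**Proposition 5.2.** *For all small $\delta>0$, $\mathrm{MF}(S)$ has a controlled stability condition $(Z_1,P_1)$ with*
$$\tfrac2d-m\delta\le t\le\tfrac2d,\qquad L\ge0 .$$
*For each $G\in\mathrm{MF}(S)$ we have*
$$\dim\operatorname{Hom}(G,F)\le C_G\,\mu_1(F)\quad\text{for }F\in P_1(0,1].\tag{5.2}$$
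*If $m=0$, then $Z_1\circ t=e^{2\pi i/d}Z_1$.*

*Proof.* **Step 1: a chain of models.** We construct maps compatible with the potentials,
$$S\leftarrow S_1\leftarrow S_2\leftarrow S_3\hookrightarrow S_4\to S_5 .$$

Let $B=(\mathbb P^1)^m$, with coordinates $(\alpha_r:\beta_r)$ and hyperplane bundles $H_r$. Put $H=\prod H_r$, and $q_I=\prod_{r\in I}\alpha_r\prod_{r\notin I}\beta_r$ for $I\subset\{1,\dots,m\}$. The formulas
$$p_j=\sum_{|I|=j}q_I^d$$
define a finite flat map $B\to\mathbb P^m$. It is the $d$-th power map on each factor, followed by the quotient by the symmetric group. It pulls $L$ back to $H^d$. So $s=tH$ satisfies $s^d\cong[2]$.

- $S_1$ is obtained by base change to $B$ and the substitutions $x_i=y_i^{a_i}$.
- $S_2$ is obtained by substituting $p'_l=\sum_Iu_{lI}q_I^{d_l}$, with new coordinates $u_{lI}$ valued in $s^{e_l}$. The $q_I$ have no common zero, so $S_2\to S_1$ is a surjection of vector bundles.
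- $S_3$ is obtained by substituting $u_{lI}=v_{lI}^{e_l}$.

Put $z_{Ii}=q_Iy_i$, and write $\tilde f(y)=f(y_1^{a_1},\dots,y_\nu^{a_\nu})$. Both $z$ and $v$ are valued in $s$. On $S_3$ the potential is
$$\widetilde W(z,v)=\sum_I\tilde g_{|I|}(z_I)+\sum_{l,I}v_{lI}^{e_l}\tilde f_l(z_I),$$
an ordinary form of degree $d$.

Let $\mathsf G$ be the finite group of substitutions
$$\alpha_r\mapsto\zeta_r\alpha_{\pi r},\quad\beta_r\mapsto\beta_{\pi r},\quad y_i\mapsto\zeta'_iy_i,\quad v_{lI}\mapsto\zeta''_{lI}v_{l,\pi I},$$
where $\pi$ is a permutation and $\zeta_r^d=(\zeta_i')^{a_i}=(\zeta''_{lI})^{e_l}\prod_{r\in I}\zeta_r^{d_l}=1$. This group acts on $S_1,S_2,S_3$ over $S$. It acts linearly on the variables $(z,v)$, preserving $\widetilde W$.

Write $\widetilde W=\sum_{b=1}^Nw_b^d$ with $w_b$ linear in $(z,v)$. By adding cancelling pairs and averaging over $\mathsf G$, we arrange that the $w_b$ span all linear forms and are permuted by $\mathsf G$. They embed $S_3$ equivariantly as a subbundle of
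$$S_4=B\times[\mathbb A^N/\mathbb G_m],\qquad W=\sum w_b^d,$$
where the character of $\mathbb G_m$ is $s$.

Finally, put $S_5=B\times[\mathbb A^N/\Gamma_N]$, where $\Gamma_N=\{(s_b)\in\mathbb G_m^N:s_1^d=\dots=s_N^d\}$.

**Step 2: stability on $S_5$.** The Thom–Sebastiani theorem [BFK] gives
$$\mathrm{Fin}(S_5)=\mathrm{MF}(S_5)\simeq D^b(\mathbb P^1)^{\otimes m}\otimes\mathrm{HMF}^{\rm gr}(w^d)^{\otimes N}.$$
The factors are derived categories of the Kronecker quiver and of $A_{d-1}$.

On $\mathbb P^1$ take $Z=-\deg+iR\operatorname{rk}$ with $R\gg0$, so that $0\le\mathcal O(1)\le\delta$. On $\mathrm{HMF}^{\rm gr}(w^d)$ take Takahashi's stability condition [Tak], which $(1)$ rotates by exactly $2/d$. Both are sparse.

Apply Corollary 3.2. The result is controlled, because the Euler form is unimodular and the classes $[\iota_*F]$ span $K_0$. Each character $s_b$ shifts phases by exactly $2/d$. Writing $s=s_1$, we have
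$$\mathsf G\text{ preserves phases},\qquad\tfrac2d\le s\le\tfrac2d,\qquad0\le H_r\le\delta.\tag{5.3}$$

We now transport this stability condition along the chain by Lemma 4.1. Each functor $\Phi$ below commutes with $\mathsf G$ and with these twists, so (5.3) persists down to $S_1$.

We will use the following consequence of (5.3). By Beilinson's resolution, any vector bundle $\mathcal V$ on $B$ has a finite left resolution by sums of $H^{-n}\prod_{r\in I}H_r^{-1}$, for some fixed $n$. Hence
$$\mathcal V\otimes U_\phi\subset U_{\phi-c\delta},\quad\text{with }c\text{ depending only on }\mathcal V.\tag{5.4}$$

**Step 3: the map $\pi:S_4\to S_5$.** This map is finite étale. Take $\Psi=\pi^*$ and $\Phi=\pi_*$, which is conservative. Then $\Phi\Psi$ is a sum of characters $\prod s_b^{n_b}$ with $\sum n_b=0$. These preserve phases.

**Step 4: the embedding $\pi:S_3\to S_4$.** Again take $\Psi=\pi^*$ and $\Phi=\pi_*$. The normal bundle is $\mathcal N\otimes s$ for a bundle $\mathcal N$ on $B$.

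By the Koszul resolution, $\Phi\Psi$ is filtered by summands of tensor powers of $\mathcal N^\vee s^{-1}[1]$. Since $1-2/d>0$, this is nonnegative for small $\delta$, by (5.4). The condition on $\Psi\iota_*$ follows from the filtration of $\pi^*\pi_*$.

For conservativity, work locally on $B$. Write $W=W|_{S_3}+\sum n_cw'_c$, with normal coordinates $n_c$ and with each $w'_c$ vanishing on the zero section. Then $\pi_*M$ is the pullback of $M$ along the local projection, tensored with the Koszul factorization of $\sum n_cw'_c$. So $\iota^*M$ is locally a summand of $\iota^*\pi_*M$. Thus $\pi_*M=0$ implies $M=0$ for $M\in\mathrm{QF}_0(S_3)$.

**Step 5: the finite flat maps $\pi:S_3\to S_2$ and $\pi:S_1\to S$.** (The second is used after Step 6.) Take $\Psi=\pi_*$ and $\Phi=\pi^!=\pi^*(-)\otimes\omega_\pi$. The trace splitting shows that $\Phi$ is conservative.

The structure sheaf of the fibre square of $\pi$ has a finite filtration by graphs of elements $g\in\mathsf G$, twisted by line bundles $M^{-1}$. Here each $M$ is a monomial in $t,s,H_r$ with nonnegative exponents. For cyclic covers this follows from the factorization $y'^a-y^a=\prod_\zeta(y'-\zeta y)$, or its homogeneous version on $\mathbb P^1$. For $(\mathbb P^1)^m\to\mathbb P^m$ it is the filtration in [Li, §4]. These filtrations combine by flat base change.

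Thus $\pi^*\pi_*$ is filtered by autoequivalences $M^{-1}\otimes g^*$. Its right adjoint $\Phi\Psi$ is filtered by their inverses. These are nonnegative by (5.3), since $t\ge2/d-m\delta>0$.

**Step 6: the surjection $\pi:S_2\to S_1$.** Its kernel is $\mathcal K=\bigoplus\mathcal K_l\otimes s^{e_l}$, with each $\mathcal K_l$ a bundle on $B$. By (5.4), $\mathcal K$ is nonnegative for small $\delta$.

Take $\Psi=\pi_*$. Since $\pi_*\iota_*=\iota_*$, its right adjoint is conservative. By local duality, that adjoint is
$$\Phi=R\Gamma_{S_2^0}\pi^*(-)\otimes\det\mathcal K^\vee[r],\qquad r=\operatorname{rk}\mathcal K.$$
In $S_2\times_{S_1}S_2$, the substack $\mathrm{pr}_1^{-1}S_2^0$ meets $\mathrm{pr}_2^{-1}S_2^0$ and the diagonal $D$ in the same locus. So for $E\in\mathrm{QF}_0(S_2)$, base change gives
$$\Phi\Psi E=\mathrm{pr}_{2*}(\mathrm{pr}_1^*E\otimes R\Gamma_D\mathcal O)\otimes\det\mathcal K^\vee[r].$$
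The pole-order filtration of $R\Gamma_D\mathcal O$ expresses this as a colimit of finite extensions of the objects $E\otimes\operatorname{Sym}^n\mathcal K$, $n\ge0$. So $\Phi\Psi$ is nonnegative.

**Step 7: conclusion.** We have obtained a controlled stability condition on $\mathrm{Fin}(S)\simeq\mathrm{MF}(S)$. The bounds on $t$ and $L$ follow from (5.3), since these bundles pull back to $sH^{-1}$ and $H^d$. If $m=0$, then $t=s$, and the identity $Z\circ s=e^{2\pi i/d}Z$ is inherited from $S_5$.

For (5.2), note that every $t^{a_i}$ and $t^{e_l}L$ raises phases by at least a positive constant. So for large $r$ the cone of $G\otimes K_r^\vee\to G$ lies in $P_1(>1)$. Then $\operatorname{Hom}(G,F)$ injects into $\operatorname{Hom}(G\otimes K_r^\vee,F)$. The object $G\otimes K_r^\vee$ is compact and supported on $S^0$, so the latter space has dimension at most $Ch(F)\le C'\mu_1(F)$. ∎

## 6. Proof of Theorem B

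We induct on the number of distinct degrees. If there is only one, then $Y=S$ and Proposition 5.2 proves the theorem, including the assertion for $k=1$.

Otherwise let $j:S\to Y$ be the inclusion, and let $i:Y'=\{p_0=\dots=p_m=0\}\to Y$ be its complement. Then $Y'$ is the hybrid model of the equations of lower degree. Put
$$\mathcal T=\mathrm{MF}(Y),\qquad\mathcal T_0=\ker j^*,\qquad\mathcal T_1=\mathrm{MF}(S).$$
Equip $\mathcal T_1$ with the stability condition of Proposition 5.2. In this section $K_n$ denotes the Koszul complex on $p_0^n,\dots,p_m^n$, and $I_n$ is the fibre of $\mathcal O\to K_n$.

**Step 1: stability on $\mathcal T_0$.** By induction, $\mathrm{MF}(Y')$ has a controlled stability condition with $c\le t\le2/d_{\min}+\varepsilon/2$ for some $c>2/d$. Therefore
$$L^{-1}=t^d[-2]\ge\kappa:=dc-2>0 .$$
The normal bundle of $Y'$ is $L^{\oplus(m+1)}$. So if $X$ is semistable of phase $\phi$, the fibre of $i^*i_*X\to X$ has phases $\ge\phi+1$. By adjunction, $i_*$ satisfies the surjectivity hypothesis of Lemma 2.1. Its image generates $\mathcal T_0$, because each $E\in\mathcal T_0$ is a summand of some $E\otimes K_n^\vee$.

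The substacks $Y^0$ and $Y'$ are transverse, so $i^*\iota_*t^a=\iota_*t^a$. Hence the central charge on $Y'$ is $Z_0\circ i_*$, where $Z_0$ is a combination of the $\chi(\iota_*t^a,-)$. In particular, $Z_0$ is defined on all of $\mathcal T$, and $|Z_0|\le Ch$.

Lemma 2.1 gives a stability condition $(Z_0,P_0)$ on $\mathcal T_0$. It has the same bounds for $t$ and $L$, and satisfies $h\le C\mu_0$.

**Step 2: extending objects from $S$.** Define subcategories of $\mathcal T$ by
$$\mathcal L_\phi=\{E:\operatorname{Hom}(E,P_0(\le\phi))=0\},\qquad\mathcal R_\phi=\{E:\operatorname{Hom}(P_0(>\phi),E)=0\}.$$
Every $E$ lies in $\mathcal L_{-N}\cap\mathcal R_N$ for some $N$, since $i^*E$ and $i^!E$ have bounded phases. Also $L^{-1}\mathcal L_\phi\subset\mathcal L_{\phi+\kappa}$ and $L\mathcal R_\phi\subset\mathcal R_{\phi-\kappa}$. So for given $E,\phi$ and all large $n$,
$$E\otimes I_n\in\mathcal L_\phi,\qquad\operatorname{Cone}(E\otimes K_n^\vee\to E)\in\mathcal R_\phi.\tag{6.1}$$

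For such $n$, put $\operatorname{tor}_{>\phi}E=(E\otimes K_n^\vee)_{>\phi}$. The cone of $\operatorname{tor}_{>\phi}E\to E$ lies in $\mathcal R_\phi$. Thus $\operatorname{tor}_{>\phi}$ is right adjoint to the inclusion $P_0(>\phi)\subset\mathcal T$. Define $\operatorname{tor}_{\ge\phi}$ in the same way.

We claim that
$$\operatorname{Hom}(E,E')\cong\operatorname{Hom}(j^*E,j^*E')\quad\text{for }E\in\mathcal L_{\phi+1},\ E'\in\mathcal R_\phi.\tag{6.2}$$
Any map $N\to E'$ with $N\in\mathcal T_0$ factors through $N_{\le\phi}$. A map killed by $j^*$ therefore factors through $P_0(\le\phi)$, and so vanishes. For the same reason, a map in the quotient is represented by a roof $E\to E''\leftarrow E'$ whose second arrow has cone in $P_0(\le\phi+1)$. The first arrow then lifts to $E'$. This proves (6.2).

Put $\mathcal W_\phi=\mathcal L_{\phi+1}\cap\mathcal R_\phi$. For any $E$ and large $n$, the object
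$$\operatorname{Cone}\big(\operatorname{tor}_{>\phi}(E\otimes I_n)\to E\otimes I_n\big)\tag{6.3}$$
lies in $\mathcal W_\phi$ and restricts to $j^*E$. Since $\mathcal W_\phi$ is closed under summands, $j^*:\mathcal W_\phi\to\mathcal T_1$ is an equivalence of additive categories. Let $\mathsf e_\phi$ be its inverse.

**Step 3: a slicing of $\mathcal T$.** Define
$$P(\phi)=\{E\in\mathcal R_\phi:\ j^*E\in P_1(\phi),\ \operatorname{Hom}(E,P_0(<\phi))=0\}.$$
It contains $P_0(\phi)$ and $\mathsf e_\phi P_1(\phi)$. If $\phi>\phi'$, a map from $P(\phi)$ to $P(\phi')$ is killed by $j^*$. It therefore factors through $P_0(\le\phi')$ and vanishes.

We construct HN filtrations by induction on the number of HN factors of $j^*E$. If $j^*E=0$, use $P_0$. Otherwise let $F$ be the first factor, of phase $\phi$. After removing $\operatorname{tor}_{>\phi}E$, we may assume $E\in\mathcal R_\phi$.

By (6.2), the map $F\to j^*E$ lifts to $\mathsf e_\phi F\to E$. Let $E_1$ be its cone, and let $E_2$ be the cone of $\operatorname{tor}_{\ge\phi}E_1\to E_1$. The fibre of $E\to E_2$ lies in $\mathcal R_\phi$. It is an extension of $\operatorname{tor}_{\ge\phi}E_1$ by $\mathsf e_\phi F$, so it lies in $P(\phi)$.

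By induction, $E_2$ has an HN filtration. Its phases are $<\phi$, because $j^*E_2\in P_1(<\phi)$ and $\operatorname{Hom}(P_0(\ge\phi),E_2)=0$. Thus $P$ is a slicing.

The Hom-vanishing argument also shows that bounds for $t$ valid for both $P_0$ and $P_1$ hold for $P$. So
$$\tfrac2d-m\delta\le t\le\tfrac2{d_{\min}}+\tfrac\varepsilon2.\tag{6.4}$$

**Step 4: a uniform bound.** We claim that there is a constant $C$ with
$$h(\mathsf e_\phi F)+\mu_0(\operatorname{tor}_{>\phi-1}\mathsf e_\phi F)\le C\mu_1(F)\quad\text{for all }\phi\text{ and }F\in P_1(\phi).\tag{6.5}$$
We may assume $\phi\in(0,1]$. Let $G$ generate the smooth category $\mathcal T$. It has bounded phases for $P$, and $j^*G$ has bounded phases for $P_1$. So Lemma 4.2 applies to the unit map $\mathsf e_\phi F\to j_*F$, with $N$ independent of $\phi$ and $F$.

By (5.2), this map factors through an extension $E'$ of at most $C\mu_1(F)$ objects $G[a]$ with $|a|\le N'$. In particular, $F$ is a summand of $j^*E'$.

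Apply (6.1) to these finitely many $G[a]$. We find $n,n'$, independent of $\phi$ and $F$, such that
$$E''=E'\otimes I_n\in\mathcal L_2,\qquad\operatorname{Cone}(D\to E'')\in\mathcal R_{-1},\quad\text{where }D=E''\otimes K_{n'}^\vee .$$
By subadditivity, $h(E'')$ and $\mu_0(D)$ are $O(\mu_1(F))$. By (6.3),
$$\mathsf e_\phi j^*E'=\operatorname{Cone}(D_{>\phi}\to E''),\qquad\operatorname{tor}_{>\phi-1}\mathsf e_\phi j^*E'=D_{(\phi-1,\phi]} .$$
So both terms in (6.5) are $O(\mu_1(F))$ for $\mathsf e_\phi j^*E'$, and hence for its summand $\mathsf e_\phi F$.

**Step 5: the central charge.** Fix $0<\eta<1/40$. Let $E\in P(\phi)$ and $F=j^*E$. By (6.2) there is a triangle
$$\mathsf e_\phi F\to E\to N,\qquad N\in\mathcal T_0 .$$
The orthogonality conditions on the first two terms give $N\in P_0[\phi,\phi+1]$. Put $N^+=N_{>\phi+\eta}$ and $N^-=N_{\le\phi+\eta}$.

The map $N^+\to\mathsf e_\phi F[1]$ factors through $M=\operatorname{tor}_{>\phi}(\mathsf e_\phi F[1])$, which lies in the heart $P_0(\phi,\phi+1]$. The map $N^+\to M$ is injective in this heart. Indeed, the map from its kernel to $N$ lifts to $E\in\mathcal R_\phi$, so it is zero.

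The function $\ell=\operatorname{Im}(e^{-i\pi(\phi+\eta/2)}Z_0)$ is nonnegative on quotients of $M_{>\phi+\eta/2}$, and this object contains $N^+$. Hence
$$\sin(\pi\eta/2)\,\mu_0(N^+)\le\ell(N^+)\le\ell(M_{>\phi+\eta/2})\le\mu_0(M)\le C\mu_1(F),$$
where the last step is (6.5).

Now put $Z=Z_1\circ j^*+\epsilon Z_0$. By (6.5) and the last estimate,
$$Z(E)=Z_1(F)+\epsilon Z_0(N^-)+O(\epsilon\mu_1(F)),\qquad h(E)=O\big(\mu_1(F)+\mu_0(N^-)\big).$$
The constants are independent of $E$, $\phi$ and $\epsilon$. The first two summands have phases in $[\phi,\phi+\eta]$. So for a sufficiently small fixed $\epsilon>0$, every nonzero $E\in P(\phi)$ satisfies
$$Z(E)\in\mathbb R_{>0}e^{i\pi[\phi-2\eta,\phi+2\eta]},\qquad h(E)\le C'|Z(E)| .$$

Lemma 2.2 gives a stability condition with charge $Z$ whose slicing is within $2\eta$ of $P$. It is controlled, by summing the last inequality over the $P$-factors of a semistable object. The bounds (6.4) worsen by at most $4\eta$. Taking $\delta$ and $\eta$ small proves Theorem B. ∎

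## 7. Consequences

**Proof of Theorem A.** Let $A$ be the homogeneous coordinate ring of $X$. Orlov's theorem [Orl] gives $\mathrm{Ku}(X)\simeq D^{\rm gr}_{\rm sg}(A)$. Since $X$ is smooth, the critical locus of $W$ is supported on $Y^0$. So the objects $\mathbb C(a)$ generate this category as a thick subcategory.

Theorem B(1) now gives a numerical central charge and a mass–Hom bound. As in [ALT], it follows that $|\chi(G,E)|\le C_G|Z(E)|$ for semistable $E$. Finitely many functionals $\chi(G,-)$ define a norm on the numerical Grothendieck group, so the full support property holds.

Finally, a stability condition with a mass–Hom bound on a smooth and proper dg category has proper good moduli spaces of semistable objects [HLR, Thm. 2.35]. ∎

**Proof of Corollary C.** (1) Apply Theorem B with $k=1$, using $\mathrm{HMF}^{\rm gr}(f)\simeq D^{\rm gr}_{\rm sg}(A)$ [Orl]. Up to a fixed twist and sign, the functionals $\chi(\mathbb C(a),-)$ are the signed counts of generators of a factorization in each degree modulo $d$. Any combination of them satisfying $Z\circ(1)=e^{2\pi i/d}Z$ is a multiple of the supertrace, by averaging over $\mathbb Z/d$. Rescale using the $\mathbb C$-action.

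(2) The global dimension is the supremum of $\phi(E')-\phi(E)$ over semistable $E,E'$ with $\operatorname{Hom}(E,E')\ne0$. The Serre functor of $D^{\rm gr}_{\rm sg}(A)$ is $(-i_X)[\dim X]$. Serre duality and Theorem B(2) therefore bound the global dimension by
$$\dim X-i_X(2/d_{\max}-\varepsilon).$$
Conversely, every global dimension is at least the upper Serre dimension [KOT, Thm. 4.2]. That dimension equals $\dim X-2i_X/d_{\max}$ by [KP, Thm. 1.7]. Let $\varepsilon\to0$. ∎

## References

- [Ach] P. Achar, *Staggered t-structures on derived categories of equivariant coherent sheaves*, IMRN (2009).
- [ALT] A. Aravena, P. Liu, J. Tevelev, *Gepner stability conditions on hypersurface categories*, arXiv:2611.05350.
- [Bay] A. Bayer, *A short proof of the deformation property of Bridgeland stability conditions*, Math. Ann. 375 (2019).
- [BFK] M. Ballard, D. Favero, L. Katzarkov, *A category of kernels for equivariant factorizations*, I: Publ. Math. IHÉS 120 (2014); II: J. Math. Pures Appl. 102 (2014).
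- [BLMS] A. Bayer, M. Lahoz, E. Macrì, P. Stellari, *Stability conditions on Kuznetsov components*, Ann. Sci. ÉNS 56 (2023).
- [BPPW] N. Broomhead, D. Pauksztello, D. Ploog, J. Woolf, *Partial compactification of stability manifolds via massless semistable objects*, arXiv:2208.03173.
- [Bri] T. Bridgeland, *Stability conditions on triangulated categories*, Ann. of Math. 166 (2007).
- [BW] J. Burke, M. Walker, *Matrix factorizations in higher codimension*, Trans. AMS 367 (2015).
- [CP] J. Collins, A. Polishchuk, *Gluing stability conditions*, Adv. Theor. Math. Phys. 14 (2010).
- [DG] W. Dwyer, J. Greenlees, *Complete modules and torsion modules*, Amer. J. Math. 124 (2002).
- [FK] D. Favero, T. Kelly, *Fractional Calabi–Yau categories from Landau–Ginzburg models*, arXiv:1610.04918.
- [Hir] Y. Hirano, *Derived Knörrer periodicity and Orlov's theorem for gauged Landau–Ginzburg models*, Compos. Math. 153 (2017).
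- [HLR] D. Halpern-Leistner, A. Robotis, *The space of augmented stability conditions*, arXiv:2501.00710.
- [Ike] A. Ikeda, *Mass growth of objects and categorical entropy*, Nagoya Math. J. 244 (2021).
- [Kaw] K. Kawatani, *Stability conditions on morphisms in a category*, arXiv preprint (2019).
- [KOT] K. Kikuta, G. Ouchi, A. Takahashi, *Serre dimension and stability conditions*, arXiv:1907.10981.
- [KP] A. Kuznetsov, A. Perry, *Serre functors and dimensions of residual categories*, arXiv:2109.02026.
- [LC] J. Le, X.-W. Chen, *Karoubianness of a triangulated category*, J. Algebra 310 (2007).
- [Li] C. Li, *A remark on stability conditions on smooth projective varieties*, arXiv:2601.22994.
- [Liu] Y. Liu, *Stability conditions on product varieties*, J. Reine Angew. Math. 770 (2021).
- [Lur] J. Lurie, *Higher Algebra*.
- [Orl] D. Orlov, *Derived categories of coherent sheaves and triangulated categories of singularities*, Progr. Math. 270 (2009).
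- [Pol] A. Polishchuk, *Constant families of t-structures on derived categories of coherent sheaves*, Mosc. Math. J. 7 (2007).
- [Tak] A. Takahashi, *Matrix factorizations and representations of quivers I*, arXiv:math/0506347.
- [Tod] Y. Toda, *Gepner type stability conditions on graded matrix factorizations*, arXiv:1302.6293.
- [Wu] D. Wu, *Construction of stability conditions on some Kuznetsov components*, arXiv:2611.02388.
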